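\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{open}{Open Problem}
\newcommand{\NP}{{\sf NP}}
\newcommand{\PP}{{\sf P}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\problemdef}[3]{\begin{center}\fbox{\begin{minipage}{.95\textwidth}
\textsc{#1}\\[2pt]
\begin{tabular}{r p{0.75\textwidth}}
\textit{Instance:} & #2\\ \textit{Question:} & #3
\end{tabular}\end{minipage}}\end{center}}

\title{Graph Covers: A Complexity Dichotomy,\\ with Applications to Injective and Star Colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A covering projection from a graph $G$ to a graph $H$ is a homomorphism that is bijective on every neighbourhood. For example, the injective $k$-colourings of a $(k-1)$-regular graph are its covering projections to $K_k$. In 1991, Abello, Fellows and Stillwell asked for the complexity of \textsc{$H$-Cover}, the problem of deciding if a given graph covers a fixed graph~$H$. We prove that for every connected graph $H$ this problem is polynomial-time solvable or \NP-complete, and we give a decidable criterion that separates the two cases. The target may have colours, loops, multiple edges and semi-edges. We also prove a dichotomy for simple input graphs, in which every hard case stays hard for graphs of arbitrarily large girth. Hence the Strong Dichotomy Conjecture for graph covers holds for all connected targets without semi-edges. We show that it is false in general, unless $\PP=\NP$. Finally, we prove that for every $k\geq 4$, \textsc{Injective $k$-Colouring} and \textsc{Star $k$-Colouring} are \NP-complete for graphs of arbitrarily large girth. This solves two open problems of Bok, Jedli\v{c}kov\'a, Martin, Ochem, Paulusma and Smith.
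\end{abstract}

\section{Introduction}\label{s-intro}

A proper colouring is \emph{injective} if no vertex has two neighbours of the same colour, and it is a \emph{star colouring} if no path on four vertices receives only two colours. Bok et al.~\cite{BJMOPS} determined the complexity of \textsc{Injective $k$-Colouring} and \textsc{Star $k$-Colouring} for every class defined by one forbidden induced subgraph. They asked what happens for graphs of large girth when $k\geq 4$ \cite[Open Problems~1 and~2]{BJMOPS}.

For a $(k-1)$-regular graph, an injective $k$-colouring is a homomorphism to $K_k$ that maps every neighbourhood bijectively onto a neighbourhood. Such a homomorphism is a \emph{covering projection}. Replacing $K_k$ by an arbitrary graph $H$ gives a family of problems that is related to \textsc{Injective $k$-Colouring} as \textsc{$H$-Colouring} is related to \textsc{$k$-Colouring}. The complexity of \textsc{$H$-Colouring} was classified by Hell and Ne\v{s}et\v{r}il~\cite{HN90}. We give the corresponding classification for covers.

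We use the general notion of a graph that is customary in this area. A \emph{graph} consists of finite sets of \emph{vertices} and \emph{darts}. Every dart $d$ has a \emph{tail}, which is a vertex, and an \emph{inverse} dart $\bar d$, where $\bar{\bar d}=d$. The \emph{head} of $d$ is the tail of $\bar d$. The darts \emph{at} a vertex are those that have it as their tail, and their number is its \emph{degree}. An \emph{edge} is a set $\{d,\bar d\}$. It is a \emph{semi-edge} if $d=\bar d$, and a \emph{loop} if $d\neq\bar d$ and the head of $d$ equals its tail. A graph is \emph{simple} if it has no semi-edges, loops or parallel edges. Vertices and darts may have colours; in particular, a directed edge is an edge whose two darts have different colours.

A \emph{covering projection} from $G$ to $H$ is a colour-preserving map $f$ from vertices to vertices and from darts to darts, such that $f(\bar d)=\overline{f(d)}$ for every dart $d$, and the darts at each vertex $u$ are mapped bijectively to the darts at $f(u)$. If such a map exists, then $G$ \emph{covers}~$H$. For a fixed connected graph $H$, the \emph{target}, we consider the following problem.

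\problemdef{$H$-Cover}{A graph $G$}{Does $G$ cover $H$?}

\noindent
The input need not be connected. As $G$ covers $H$ if and only if each of its components does, the restriction to connected inputs is equivalent under Turing reductions. Our research question goes back to Abello, Fellows and Stillwell~\cite{AFS91}.

\medskip
\noindent
\emph{For which graphs $H$ is {\sc $H$-Cover} polynomial-time solvable, and for which is it \NP-complete?}

\paragraph*{Known Results}

Bodlaender~\cite{Bo89} proved \NP-completeness when $H$ is part of the input, and the first hard fixed targets were found in~\cite{AFS91}. Kratochv\'il, Proskurowski and Telle~\cite{KPT98} classified the simple targets with at most six vertices. They also solved, via \textsc{2-Sat}, the case where $H$ is simple and every class of its degree partition has size at most~$2$. Their work~\cite{KPT97a}, completed by Fiala (see the survey~\cite{FK08}), shows that every simple $r$-regular target with $r\geq 3$ is hard. In~\cite{KPT97b} they reduced the problem for simple targets to the problem for coloured mixed multigraphs of minimum degree at least~$3$, and classified such targets with two vertices. Kratochv\'il, Telle and Tesa\v{r}~\cite{KTT16} classified the undirected multigraphs with three vertices.

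For targets with semi-edges, classifications are known for graphs with one or two vertices~\cite{BFHJK21} and for graphs whose degree partition has classes of size at most~$2$~\cite{BFJKS23}. In all these cases the algorithms accept arbitrary inputs, whereas the hardness proofs need only simple inputs. The \emph{Strong Dichotomy Conjecture} of Bok, Fiala, Jedli\v{c}kov\'a, Kratochv\'il and Rz\k{a}\.{z}ewski~\cite{BFJKR24} states that this always happens: for every $H$, \textsc{$H$-Cover} is polynomial-time solvable for arbitrary inputs or \NP-complete for simple inputs. To the best of our knowledge, no general dichotomy was known, even for simple targets.

Bulatov~\cite{Bu17} and Zhuk~\cite{Zh20} proved the dichotomy conjecture of Feder and Vardi~\cite{FV98} for constraint satisfaction problems (CSPs). Their theorem does not apply to \textsc{$H$-Cover} directly. An instance of \textsc{$H$-Cover} has bounded degree, each vertex occurs in a prescribed set of constraints, and a solution uses all vertices of $H$ equally often. So there is no evident way to copy a variable, or to dispose of the unused parts of a gadget.

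\paragraph*{Our Complexity Results and Methodology}

The \emph{girth} of a graph without semi-edges is the minimum length of a cycle, where loops and pairs of parallel edges are cycles of length $1$ and~$2$. We prove the following three theorems in Sections~\ref{s-dich}--\ref{s-col}, respectively.

\begin{theorem}\label{t-main}
Let $H$ be a connected graph.
\begin{enumerate}
\item[(i)] {\sc $H$-Cover} is polynomial-time solvable or \NP-complete.
\item[(ii)] {\sc $H$-Cover} is polynomial-time solvable for graphs without semi-edges, or, for every $g\geq 3$, it is \NP-complete for simple graphs of girth at least~$g$.
\end{enumerate}
In both statements the two cases are separated by a decidable condition on $H$.
\end{theorem}

\begin{theorem}\label{t-strong}
The Strong Dichotomy Conjecture holds for every connected target without semi-edges. However, there is a connected uncoloured graph $H$ on $28$ vertices such that {\sc $H$-Cover} is \NP-complete, but polynomial-time solvable for graphs without semi-edges. So the conjecture is false unless $\PP=\NP$.
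\end{theorem}

\begin{theorem}\label{t-col}
Let $k\geq 4$ and $g\geq 3$.
\begin{enumerate}
\item[(i)] {\sc Injective $k$-Colouring} is \NP-complete for $(k-1)$-regular bipartite graphs of girth at least~$g$.
\item[(ii)] {\sc Star $k$-Colouring} is \NP-complete for graphs of girth at least~$g$.
\end{enumerate}
\end{theorem}

\noindent
Table~\ref{t-table} shows the classification behind Theorem~\ref{t-main}. In Section~\ref{s-red} we remove the vertices of degree at most~$2$ from the target and define the terms in the table. One explicit consequence is the following. If $H$ is simple, has minimum degree at least~$3$, and some vertex has three neighbours in one class of the degree partition, then \textsc{$H$-Cover} is \NP-complete.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
target & simple inputs of girth at least $g$ & arbitrary inputs\\
\hline
trivial & polynomial time & polynomial time\\
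reduced, not tame & \NP-complete & \NP-complete\\
reduced, tame & equivalent to $\CSP(\Gamma_H)$ & equivalent to $\CSP(\Gamma^+_H)$\\
\hline
\end{tabular}
\caption{The complexity of \textsc{$H$-Cover}. Every connected target is trivial or equivalent to a reduced one. The last row is decided by the theorem of Bulatov and Zhuk.}\label{t-table}
\end{table}

Our main tool, developed in Section~\ref{s-mirror}, is a \emph{mirror} gadget. It behaves exactly like a single vertex, except that each of its darts is replaced by the inverse dart. Mirrors remove both obstacles mentioned above. Joining ordinary vertices to mirrors copies values, and gluing a partial construction to its mirror image completes it without adding any constraint.

A mirror is obtained by deleting one vertex from a graph that covers $H$ in many ways. This idea comes from the multicovers of Kratochv\'il, Proskurowski and Telle~\cite{KPT97a} for regular targets, and we build the graph by a counting argument in the manner of Leighton~\cite{Le82}. The difficulty is to force the neighbours of the deleted vertex to behave as if it were still present. The new step is to build a complete set of parity checks into the same graph. Each check acts like the parity lemma for $3$-edge-colourings~\cite{Is75}, and together they exclude all unwanted behaviour, whatever the target.

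\section{Reduced Targets}\label{s-red}

A graph $H$ is \emph{typed} if its vertices and darts have \emph{types} that obey the following rules. The type $c$ of a dart determines the type of its tail and the type $\bar c$ of its inverse. Moreover, all vertices of the tail type of $c$ have the same number $n_c\geq 1$ of darts of type~$c$. A graph is \emph{$H$-typed} if its vertices and darts have types of $H$ that obey the same rules, with the same tail types, inverse types and numbers $n_c$, and each of its semi-edges has the type of some semi-edge of~$H$. The problem \textsc{Typed $H$-Cover} is to decide if a given $H$-typed graph has a type-preserving covering projection to~$H$. A typed graph is \emph{reduced} if it is connected and has minimum degree at least~$3$.

The next lemma is essentially the reduction from~\cite{KPT97b}. We give a proof because we must keep track of semi-edges and girth. We call $H$ \emph{trivial} if the procedure in the proof stops in Step~2.

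\begin{lemma}\label{l-reduce}
Let $H$ be a connected graph. If $H$ is trivial, then {\sc $H$-Cover} is polynomial-time solvable. Otherwise one can compute a reduced graph $H'$ such that the following holds.
\begin{enumerate}
\item[(i)] {\sc $H$-Cover} reduces to {\sc Typed $H'$-Cover}, and inputs without semi-edges are mapped to inputs without semi-edges.
\item[(ii)] {\sc Typed $H'$-Cover} reduces to {\sc $H$-Cover}, and simple inputs of girth at least $g$ are mapped to simple inputs of girth at least~$g$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: types.} Partition the vertices by colour. Repeatedly refine the partition according to the multiset, over the darts $d$ at a vertex, of the triples (colour of $d$, colour of $\bar d$, class of the head of $d$). The final classes form the \emph{degree partition}, and they are the vertex types. The type of a dart $d$ consists of the colours of $d$ and $\bar d$ and the types of its tail and head. This makes $H$ a typed graph.

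Given an input $G$, run the refinement on the disjoint union of $G$ and $H$. A covering projection preserves the classes in every round, and hence the types. So we may reject $G$ unless it becomes $H$-typed. Conversely, take an $H$-typed graph and keep only the colours that its types determine. By induction on the rounds, each of its vertices stays in the same class as the vertices of $H$ of its type. Hence all its covering projections to $H$ preserve the given types. So it suffices to consider \textsc{Typed $H$-Cover}.

\emph{Step 2: degree $1$.} Suppose $H$ has a vertex of degree at least~$3$ and a vertex of degree~$1$, say of type $b$. As $H$ is connected, the neighbour of the latter vertex is not of type $b$. Delete all vertices of type $b$, with their edges, from the target and the input. The target remains connected and typed. The answer does not change, because the deleted darts at a remaining vertex can be mapped by any bijection. Every input for the new target arises in this way, by attaching pendant vertices, and this creates no cycles.

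Repeat this as long as possible. If the target now has maximum degree at most~$2$, then we stop. In that case a covering projection of a connected input with at least one dart is determined by the image of one dart, so the problem is polynomial-time solvable.

\emph{Step 3: degree $2$.} Now $H$ has minimum degree at least~$2$ and some vertex of degree at least~$3$. If the head of a dart $d$ has degree~$2$, then the \emph{successor} of $d$ is the dart at this head other than $\bar d$. A \emph{thread} is a sequence of darts $d_1,\dots,d_m$, each the successor of the previous one, such that the tail of $d_1$ and the head of $d_m$ have degree at least~$3$. Its \emph{reverse} is the thread $\bar d_m,\dots,\bar d_1$. The successor map is injective and $H$ is connected, so every dart of $H$ occurs exactly once in exactly one thread. The type of a dart determines the type of its successor. Hence the same holds in every $H$-typed graph $G$, and the type of $d_1$ determines $m$ and the types of $d_2,\dots,d_m$.

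Let $G'$ have the vertices of $G$ of degree at least~$3$ as its vertices and the threads as its darts. A thread has the tail and the type of its first dart, and its inverse is its reverse. Define $H'$ in the same way; it is reduced. A covering projection $G\to H$ maps threads to threads, and a covering projection $G'\to H'$ extends dart by dart along the threads. So $G$ covers $H$ if and only if $G'$ covers $H'$. A thread equals its reverse only if its middle dart is a semi-edge. This proves~(i), where we reject if $G'$ has a semi-edge of a type that no semi-edge of $H'$ has.

For (ii), replace every edge of an $H'$-typed graph by a path with the prescribed types. For a semi-edge, copy the path of $H$ that gives rise to a semi-edge of the same type in $H'$. Subdividing edges preserves simplicity and does not decrease the girth.
\end{proof}

\noindent
Let $H$ be reduced. We say that $H$ is \emph{tame} if, whenever $n_c\geq 3$, the darts of type $c$ at any one vertex have a common head and include at most one semi-edge. We define the following relations on $V(H)$.
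\begin{itemize}
\item For every dart type $c$, the relation $R_c$ consists of all tuples $(x,y_1,\dots,y_{n_c})$ such that $x$ has the tail type of $c$, and $y_1,\dots,y_{n_c}$ are the heads of the darts of type $c$ at $x$, in any order and with multiplicity.
\item If $c=\bar c$ and $n_c=2$, then $O_c$ is the set of vertices that lie on an odd cycle of edges of type~$c$ (a loop is an odd cycle).
\item If $c=\bar c$, $n_c=2$ and $H$ has a semi-edge of type $c$, then $Z_c$ is the set of vertices that have such a semi-edge.
\end{itemize}
Let $\Gamma_H$ consist of the relations $R_c$ and $O_c$, and let $\Gamma_H^+$ consist of these and the relations $Z_c$.

For a finite set $\Gamma$ of relations on a finite domain, an instance of $\CSP(\Gamma)$ is a set of constraints $R(z_1,\dots,z_r)$, where $R\in\Gamma$ and the $z_i$ are variables, not necessarily distinct. The question is if some assignment of values satisfies all constraints. An operation on the domain \emph{preserves} $R$ if applying it coordinatewise to tuples of $R$ gives a tuple of $R$. We use the CSP dichotomy in the following form; see~\cite{KMM14} for the identity.

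\begin{theorem}[\cite{Bu17,Zh20}]\label{t-csp}
If some $4$-ary operation $s$ with $s(a,r,e,a)=s(r,a,r,e)$ for all $a,e,r$ preserves every relation of $\Gamma$, then $\CSP(\Gamma)$ is polynomial-time solvable. Otherwise $\CSP(\Gamma)$ is \NP-complete.
\end{theorem}

\noindent
We also need a well-known fact.

\begin{lemma}\label{l-lift}
For every $g$, every graph without semi-edges is covered by a graph without semi-edges that has girth at least~$g$.
\end{lemma}

\begin{proof}
Let $X$ have edge set $E$. Define a cover of $X$ with vertices $(u,a)$ and darts $(d,a)$ for $a\in\FF^E$. If $d$ has tail $u$, then $(d,a)$ has tail $(u,a)$ and inverse $(\bar d,a')$, where $a'$ differs from $a$ exactly in the coordinate $\{d,\bar d\}$. A cycle of this cover projects to a closed non-backtracking walk that uses every edge an even number of times. The edges of the walk contain a cycle, so the girth has at least doubled. Repeat the construction as often as necessary.
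\end{proof}

\section{A General Gadget Construction}\label{s-mirror}

Throughout this section, $H$ is a fixed reduced graph and $g\geq 3$ is a fixed integer. An \emph{open graph} is defined like an $H$-typed graph, except that some darts, called \emph{dangling}, have no inverse. Dangling darts have a tail and a type, and they count towards the numbers $n_c$. We may \emph{join} two dangling darts of types $c$ and $\bar c$ by making them inverse to each other. A \emph{projection} of an open graph is a type-preserving map $f$ to $H$ that maps the darts at each vertex $u$ bijectively to the darts at $f(u)$, and that satisfies $f(\bar d)=\overline{f(d)}$ whenever $d$ is not dangling.

Let $V_b$ be the set of vertices of $H$ of type $b$, and let $D_c$ be the set of darts of $H$ of type~$c$. If $c$ has tail type $b$, then
\begin{equation}\label{e-count}
n_c|V_b|=|D_c|=|D_{\bar c}|.
\end{equation}
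For every vertex type $b$ we fix a set $I_b$ of \emph{positions}. Each position $i$ has a type $c(i)$, and there are $n_c$ positions of each type $c$ with tail type $b$. Note that $|I_b|\geq 3$. We index the darts at every vertex of type $b$ of an open graph by $I_b$, respecting types. A \emph{$b$-star} is a tuple $(e_i)_{i\in I_b}$ with $e_i\in D_{c(i)}$ that lists all darts at one vertex of $H$, its \emph{centre}. Let $S_b$ be the set of $b$-stars. So a projection assigns a $b$-star to every vertex of type~$b$.

A \emph{$b$-check} is a tuple $(\psi_i)_{i\in I_b}$ of functions $\psi_i\colon D_{c(i)}\to\FF$ such that
\begin{equation}\label{e-check}
\sum_{i\in I_b}\psi_i(e_i)=0
\end{equation}
for every $b$-star $(e_i)$. The $b$-checks form a vector space $C_b$ over $\FF$.

\begin{lemma}\label{l-check}
Let $b$ be a vertex type.
\begin{enumerate}
\item[(i)] For each $i\in I_b$, all functions $D_{c(i)}\to\FF$ occur equally often as the $i$th entry of a $b$-check.
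\item[(ii)] If a tuple $(e_i)_{i\in I_b}$ with $e_i\in D_{c(i)}$ satisfies~\eqref{e-check} for every $b$-check, then it is a $b$-star.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Taking the $i$th entry is a linear map, so it suffices to show that it is surjective. Let $\psi\colon D_{c(i)}\to\FF$. Put $\psi$ in every position of type $c(i)$ and the zero function in all other positions. The sum of these functions on a star depends only on its centre $x$; call it $\sigma(x)$. Choose a position $j\neq i$, and add to its entry the function that maps a dart with tail $x$ to $\sigma(x)$. The result is a check with $i$th entry $\psi$.

(ii) Fix a position $j$ and let $x$ be the tail of $e_j$. Let $\chi$ be the indicator function of the darts at $x$. For $i\neq j$, the tuple with $\chi$ in positions $i$ and $j$ and zero elsewhere is a check. Hence every $e_i$ has tail $x$. Now let $e$ be a dart at $x$, say of type $c$. Put the indicator function of $e$ in every position of type $c$ and zero elsewhere, and then add $\chi$ in position $j$. This is again a check, so $e$ occurs an odd number of times among the $e_i$. Thus each of the $|I_b|$ darts at $x$ occurs in the tuple, and therefore each occurs exactly once.
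\end{proof}

\noindent
The next lemma is the core of the paper.

\begin{lemma}\label{l-mirror}
For every vertex type $b$ there is an open graph $M_b$ whose dangling darts are $t_i$ $(i\in I_b)$, with $t_i$ of type $\overline{c(i)}$, such that the following holds.
\begin{enumerate}
\item[(i)] A tuple $(e_i)_{i\in I_b}$ is a $b$-star if and only if $M_b$ has a projection $f$ with $f(t_i)=\bar e_i$ for all~$i$.
\item[(ii)] $M_b$ is simple and has girth at least $g$, and the tails of the darts $t_i$ are pairwise at distance at least~$g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be an integer that is at least $|S_b|$ and at least $|C_b|$. For every dart type $c$ and every vertex type $a$, define sets of \emph{labels}
\[
\Lambda_c=\bigl(D_c\times\FF^{D_c}\bigr)^m\qquad\text{and}\qquad L_a=(S_a\times C_a)^m .
\]
For $\psi\colon D_c\to\FF$, define $\bar\psi\colon D_{\bar c}\to\FF$ by $\bar\psi(\bar e)=\psi(e)$. Applying $(e,\psi)\mapsto(\bar e,\bar\psi)$ in each of the $m$ coordinates gives a bijection $\lambda\mapsto\bar\lambda$ from $\Lambda_c$ to $\Lambda_{\bar c}$, with $\bar{\bar\lambda}=\lambda$.

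For $i\in I_a$, taking the $i$th entry of all stars and checks gives a map $L_a\to\Lambda_{c(i)}$. All its fibres have the same size. This follows from Lemma~\ref{l-check}(i) and the fact that all darts of $D_{c(i)}$ occur equally often as the $i$th entry of an $a$-star.

Let $q=2\prod_a|L_a|$. For every vertex type $a$ and every label in $L_a$, take $q|V_a|/|L_a|$ vertices of type $a$ with this label; this number is even. Give each of them a dart in every position $i\in I_a$, and label this dart by the image of the vertex label in $\Lambda_{c(i)}$. If $c$ has tail type $a$, then the number of darts of type $c$ with a given label $\lambda$ is
\[
\frac{q\,|V_a|\,n_c}{|\Lambda_c|}=\frac{q\,|D_c|}{|\Lambda_c|}.
\]
This number is even, and by~\eqref{e-count} it equals the number of darts of type $\bar c$ with label $\bar\lambda$. So we can join all darts in pairs, without semi-edges, such that inverse darts have labels of the form $\lambda$ and~$\bar\lambda$. By Lemma~\ref{l-lift}, the resulting graph has a cover $M$ of girth at least $g+2$. We lift all types, positions and labels to~$M$.

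By the choice of $m$, some vertex $v$ of $M$ of type $b$ has a label in which every $b$-star and every $b$-check occurs. Let $d_i$ $(i\in I_b)$ be the darts at $v$. We obtain $M_b$ by deleting $v$ and the darts $d_i$, so that the darts $t_i=\bar d_i$ become dangling. Statement~(ii) follows from the girth of~$M$.

To prove (i), first let $(e_i)$ be a $b$-star. It occurs in some coordinate of the label of $v$. The stars in this coordinate of all vertex labels form a covering projection of $M$, because inverse darts receive inverse values. Its restriction to $M_b$ maps $t_i$ to $\bar e_i$.

Conversely, let $f$ be any projection of $M_b$, and define $e_i$ by $f(t_i)=\bar e_i$. Let $(\psi_i)$ be a $b$-check. It occurs in some coordinate of the label of $v$. For every dart $d$ of $M$, let $\psi_d$ be the function in this coordinate of the label of $d$. At every vertex $u\neq v$ the functions $\psi_d$ form a check and the values $f(d)$ form a star. Hence
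\[
\sum_{d\text{ at }u}\psi_d(f(d))=0 .
\]
Add these equations over all $u\neq v$. If $d$ is not dangling in $M_b$, then $d\neq\bar d$ and $\psi_{\bar d}(f(\bar d))=\psi_d(f(d))$, so these two terms cancel. What remains is
\[
0=\sum_{i\in I_b}\psi_{t_i}(f(t_i))=\sum_{i\in I_b}\psi_i(e_i).
\]
As the check was arbitrary, $(e_i)$ is a $b$-star by Lemma~\ref{l-check}(ii).
\end{proof}

\noindent
We call a copy of $M_b$ a \emph{mirror} of type $b$, and we call $t_i$ its dart in position $i$. Under a projection $f$, a mirror \emph{shows} the dart $\overline{f(t_i)}$ in position $i$, whereas an ordinary vertex shows the image of its dart in position $i$. Both can show exactly the $b$-stars. If we join a dart of an ordinary vertex to a dart of a mirror, in positions of the same type, then we impose exactly the condition that they show the same dart there. In particular, their stars then have the same centre.

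Our first use of mirrors is to get rid of dangling darts.

\begin{lemma}\label{l-close}
Given an open graph $N$, we can construct in polynomial time an $H$-typed graph $G$ that covers $H$ if and only if $N$ has a projection. If $N$ has no semi-edges, then $G$ is simple and has girth at least~$g$.
\end{lemma}

\begin{proof}
Let $N^*$ be obtained by replacing every vertex of $N$ by a mirror of its type. For a dart $d$ of $N$, let $d^*$ be the mirror dart in the same position. If $d$ is not dangling, then we make $(\bar d)^*$ the inverse of $d^*$. By Lemma~\ref{l-mirror}(i), a map $\varphi$ on the darts of $N$ comes from a projection of $N$ if and only if $N^*$ has a projection that maps each $d^*$ to $\overline{\varphi(d)}$.

Apply the same operation to $N^*$ to obtain $N^{**}$. Let $G$ be the disjoint union of $N^*$ and $N^{**}$, in which $d^*$ is joined to $d^{**}$ for every dangling dart $d$ of $N$. A projection $\varphi$ of $N$ gives projections of $N^*$ and $N^{**}$ that map $d^*$ to $\overline{\varphi(d)}$ and $d^{**}$ to $\varphi(d)$. Together they form a covering projection of~$G$. Conversely, a covering projection of $G$ restricts to a projection of $N^*$, which gives a projection of~$N$.

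The graph $G$ consists of a linear number of disjoint mirrors whose dangling darts have been given inverses. If $N$ has no semi-edges, then neither has $G$. Every cycle of $G$ either lies within one mirror or passes through a mirror between two distinct darts $t_i$ and $t_j$. In both cases it has length at least $g$ by Lemma~\ref{l-mirror}(ii).
\end{proof}

\noindent
Our second use of mirrors is to copy values. This is where we need minimum degree at least~$3$. A vertex of an open graph is \emph{free} if it has a dangling dart.

\begin{lemma}\label{l-equal}
Let $N$ be an open graph, and let $U_1,\dots,U_r$ be disjoint sets of free vertices, each consisting of vertices of one type. We can construct in polynomial time an $H$-typed graph $G$ that covers $H$ if and only if $N$ has a projection that is constant on every $U_j$. If $N$ has no semi-edges, then $G$ is simple and has girth at least~$g$.
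\end{lemma}

\begin{proof}
Let $d$ and $d'$ be dangling darts at vertices of type $b$, in positions $i$ and $i'$. We describe how to \emph{link} them. Choose positions $k\notin\{i,i'\}$ and $j\notin\{i,k\}$. Add two mirrors $m,m'$ and an ordinary vertex $w$, all of type $b$. Join $d$ to position $i$ of $m$, join $m$ and $w$ in position $j$, join $w$ and $m'$ in position $k$, and join position $i'$ of $m'$ to $d'$. The other new darts remain dangling.

In every projection, the images of $d$ and $d'$ now have the same tail. Conversely, let $e\in D_{c(i)}$ and $e'\in D_{c(i')}$ be any darts with the same tail $x$. As $k\neq i'$, there is a dart $a'\neq e'$ of type $c(k)$ at~$x$. As $i,j,k$ are distinct, there is a dart $a\notin\{e,a'\}$ of type $c(j)$ at $x$. Two distinct darts at $x$, placed in distinct positions of their types, extend to a star. So $m$ can show $e$ and $a$, while $w$ shows $a$ and $a'$, and $m'$ shows $a'$ and $e'$. Hence a link imposes exactly the condition that the two tails have the same image.

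For each of the given sets $\{u_1,\dots,u_p\}$, add new vertices $w_1,\dots,w_p$ of the same type. Link a dangling dart of $u_h$ to a dart of $w_h$ for $h\leq p$, and link a second dart of $w_h$ to a third dart of $w_{h+1}$ for $h<p$. Then apply Lemma~\ref{l-close}.
\end{proof}

\noindent
An open graph $N$ with disjoint non-empty sets $U_1,\dots,U_r$ of free vertices, each of one type, \emph{defines} the relation that consists of all $(x_1,\dots,x_r)$ such that some projection of $N$ maps every vertex of $U_j$ to $x_j$, for all~$j$.

\begin{lemma}\label{l-define}
Every relation of $\Gamma_H^+$ is defined by an open graph, and every relation of $\Gamma_H$ is defined by an open graph without semi-edges.
\end{lemma}

\begin{proof}
In each construction, the darts that we do not mention are dangling. The relation $Z_c$ is defined by a single vertex with a semi-edge of type $c$.

For $O_c$, take a cycle of edges of type $c$ whose length is the product of all odd numbers up to $|V(H)|$, and let $U_1$ consist of one of its vertices. This vertex is free, as $n_c=2$. The edges of $H$ of type $c$ form cycles, and paths with a semi-edge at both ends. Our cycle covers each odd cycle among them, with any prescribed image of the chosen vertex. The other components have a proper $2$-edge-colouring, so no odd cycle covers them.

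It remains to define $R_c$. Let $n=n_c$, and let $b$ and $b'$ be the tail types of $c$ and $\bar c$. We would like to use a vertex together with its $n$ neighbours, but that vertex might not be free. We therefore pass its value to a free vertex. Take vertices $u,u_0,w_0,w_1$ and mirrors $m_0,m_1$ of type~$b$, and vertices $v_0,\dots,v_n$ of type $b'$. Let $d_1,\dots,d_n$ be the darts of type $c$ at $u$. Call the position of $d_1$ position~$1$, and call some other position position~$2$. Let $d_0$ be the dart of $u_0$ in position~$1$. For $2\leq j\leq n$, join $d_j$ to a dart of type $\bar c$ at $v_j$. For $h\in\{0,1\}$, join
\begin{itemize}
\item $d_h$ to position $1$ of $m_h$,
\item position $1$ of $w_h$ to a dart of type $\bar c$ at $v_h$,
\item position $2$ of $m_h$ to position $2$ of $w_{1-h}$, and
\item every other position of $m_h$ to the same position of $w_h$.
\end{itemize}
The sets are $\{u_0\},\{v_0,v_1\},\{v_2\},\dots,\{v_n\}$, in this order. Their vertices are free.

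Let $f$ be a projection with $f(v_0)=f(v_1)$. Since $|I_b|\geq 3$, the stars shown by $u,u_0,m_0,m_1,w_0,w_1$ all have the same centre $x$. The two mirrors together show every dart at $x$ twice, and so do $w_0$ and $w_1$. Outside position~$1$ the two pairs show the same multiset of darts, so they also do so in position~$1$. Hence $f(d_1)$ is shown in position~$1$ by $w_0$ or $w_1$, and therefore its head is $f(v_0)=f(v_1)$. For $j\geq 2$ the head of $f(d_j)$ is $f(v_j)$. So $(f(u_0),f(v_1),\dots,f(v_n))\in R_c$.

Conversely, let $(x,y_1,\dots,y_n)\in R_c$. Choose a star with centre $x$ whose entry in the position of $d_j$ has head $y_j$, for all $j$. Let $u,u_0,m_0,m_1,w_0,w_1$ all show this star. This extends to a projection that maps $v_0$ to $y_1$ and $v_j$ to $y_j$ for $j\geq 1$.
\end{proof}

\begin{lemma}\label{l-simulate}
$\CSP(\Gamma_H^+)$ reduces to {\sc Typed $H$-Cover}, and $\CSP(\Gamma_H)$ reduces to {\sc Typed $H$-Cover} for simple graphs of girth at least~$g$.
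\end{lemma}

\begin{proof}
Given an instance, take a disjoint copy of the open graph from Lemma~\ref{l-define} for each constraint. For each variable $z$, let $U_z$ be the union of the sets that belong to the occurrences of $z$. If some $U_z$ contains vertices of two types, then we have a no-instance. Otherwise the solutions are exactly the assignments given by the projections that are constant on every $U_z$, and we apply Lemma~\ref{l-equal}.
\end{proof}

\section{The Dichotomy}\label{s-dich}

In this section we prove Theorem~\ref{t-main}. Let $F(s,\ell)$ be the graph with one vertex, $s$ semi-edges and $\ell$ loops. We use the following result of Bok, Fiala, Hlin\v{e}n\'y, Jedli\v{c}kov\'a and Kratochv\'il.

\begin{theorem}[\cite{BFHJK21}]\label{t-onevertex}
If $s\geq 2$ and $s+\ell\geq 3$, then {\sc $F(s,\ell)$-Cover} is \NP-complete for simple graphs. If $s\leq 1$, then it is polynomial-time solvable for all graphs.
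\end{theorem}

\noindent
We first deal with the targets that are not tame.

\begin{lemma}\label{l-wild}
Let $H$ be reduced and not tame. For every $g\geq 3$, {\sc Typed $H$-Cover} is \NP-complete for simple graphs of girth at least~$g$.
\end{lemma}

\begin{proof}
Let $J$ be the instance of $\CSP(\Gamma_H)$ with a variable $z_x$ for every $x\in V(H)$ and a constraint $R_c(z_x,z_{y_1},\dots,z_{y_n})$ for every $c$ and every $(x,y_1,\dots,y_n)\in R_c$. Its solutions are the maps $h\colon V(H)\to V(H)$ that preserve all relations $R_c$. The identity is a solution. Every solution $h$ preserves types, and its image contains all neighbours of each of its elements. As $H$ is connected, $h$ is a permutation.

\smallskip
\noindent
\emph{Case 1: for some type $c$ with $n=n_c\geq 3$, the darts of type $c$ at some vertex $x$ have no common head.}
List their heads as $y_1,\dots,y_n$ such that $y_1,y_2,y_3$ are not all equal. For new variables $p,q,r$, consider the constraint
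\[
R_c(z_x,p,q,r,z_{y_4},\dots,z_{y_n}).
\]
Given a solution $h$ of $J$, it holds if and only if the values of $p,q,r$ are a rearrangement of $h(y_1),h(y_2),h(y_3)$. If $y_1,y_2,y_3$ are distinct, then we reduce from \textsc{$3$-Colouring}: we add to $J$ one such constraint for every edge $pq$, with a new variable $r$ each time. Otherwise exactly two of them are equal, and we reduce from \textsc{Positive $1$-in-$3$-Sat}~\cite{Sc78}, adding one constraint for every clause. In both cases we finish by Lemma~\ref{l-simulate}.

\smallskip
\noindent
\emph{Case 2: Case 1 does not apply.}
Then for some type $c$ with $n_c\geq 3$, some vertex has at least two semi-edges of type $c$. This vertex belongs to the set $X$ of vertices $y$ with $(y,\dots,y)\in R_c$. For $y\in X$, the darts of type $c$ at $y$ form a graph $F_y=F(s_y,\ell_y)$ with $s_y+2\ell_y=n_c$. Choose $x\in X$ with $s_x$ maximum. Then $s_x\geq 2$ and $s_x+\ell_x\geq 3$. By Theorem~\ref{t-onevertex}, it is \NP-complete to decide if a simple $n_c$-regular graph $K$ covers $F_x$. If it does, then it covers $F_y$ for every $y\in X$. Indeed, the preimages of two semi-edges together form a $2$-factor of $K$, which covers a loop.

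Regard $K$ as an open graph in which all edges have type $c$ and all further darts are dangling. If there are no further darts, then $H=F_x$, as $H$ is connected, and we apply Lemma~\ref{l-close} to $K$. Otherwise all vertices of $K$ are free. Take the open graph and the sets $U_z$ constructed for $J$ in the proof of Lemma~\ref{l-simulate}. For every $y\in X$, add a disjoint copy of $K$ and put its vertices into $U_{z_y}$.

A projection that is constant on all these sets exists if and only if $J$ has a solution $h$ such that $K$ covers $F_{h(y)}$ for all $y\in X$. Every solution permutes $X$. So this holds if and only if $K$ covers $F_x$, and we finish by Lemma~\ref{l-equal}.
\end{proof}

\noindent
For tame targets we prove the converse of Lemma~\ref{l-simulate}.

\begin{lemma}\label{l-tame}
Let $H$ be reduced and tame. Then {\sc Typed $H$-Cover} reduces to $\CSP(\Gamma_H^+)$, and its restriction to graphs without semi-edges reduces to $\CSP(\Gamma_H)$.
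\end{lemma}

\begin{proof}
Let $G$ be $H$-typed. For a type $c=\bar c$, a \emph{$c$-component} of $G$ or $H$ is a component of the subgraph formed by the edges of type $c$. A covering projection maps each $c$-component onto a $c$-component.

Suppose $c=\bar c$ and $n_c\geq 3$. Let $F_c=F(n_c\bmod 2,\lfloor n_c/2\rfloor)$. As $H$ is tame, each $c$-component of $H$ is either $F_c$ or consists of two vertices joined by $n_c$ parallel edges. In both cases it covers $F_c$. Using Theorem~\ref{t-onevertex}, we test if every $c$-component of $G$ covers $F_c$, and we reject $G$ if not.

We now construct an instance whose variables are the vertices of $G$. It has three kinds of constraints.
\begin{itemize}
\item $R_c(u,v_1,\dots,v_{n_c})$, whenever $v_1,\dots,v_{n_c}$ are the heads of the darts of type $c$ at $u$.
\item $O_c(u)$, whenever $c=\bar c$, $n_c=2$ and $u$ lies on an odd cycle of edges of type $c$.
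\item $Z_c(u)$, whenever $n_c=2$ and $u$ has a semi-edge of type $c$.
\end{itemize}
The vertex map of every covering projection is a solution; for $O_c$ we use again that an odd cycle covers only odd cycles.

Conversely, let $f$ be a solution. It preserves vertex types, and we extend it to the darts. Suppose $H$ has exactly $\mu\geq 1$ darts of type $c$ with tail $x$ and head $y$. Let $A$ be the set of darts of $G$ of type $c$ with tail in $f^{-1}(x)$ and head in $f^{-1}(y)$. By the constraints $R_c$ and $R_{\bar c}$, every dart of $G$ lies in such a set, every vertex of $f^{-1}(x)$ is the tail of exactly $\mu$ darts of $A$, and every vertex of $f^{-1}(y)$ is the head of exactly $\mu$ of them.

First suppose $(c,x,y)\neq(\bar c,y,x)$. Then $A$ contains no inverse of any of its darts. We view $A$ as a $\mu$-regular bipartite multigraph between disjoint copies of $f^{-1}(x)$ and $f^{-1}(y)$. By K\H{o}nig's theorem it splits into $\mu$ perfect matchings. We map them to the $\mu$ darts of $H$, and we map inverses to inverses. This also deals with the triple $(\bar c,y,x)$.

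Now suppose $c=\bar c$ and $x=y$. If $\mu=1$, then we map all darts of $A$ to the unique semi-edge of type $c$ at $x$. If $\mu\geq 2$, then $\mu=n_c$ by tameness, so $A$ is the set of darts of a union of $c$-components. Let $K$ be one of them. We need that $K$ covers the $c$-component of $x$. If $n_c\geq 3$, then this was tested above. If $n_c=2$ and $x$ has a loop of type $c$, then $x$ has no semi-edge of type~$c$. Hence $K$ has no semi-edge, so it is a cycle and covers the loop. If $n_c=2$ and $x$ has two semi-edges of type $c$, then $x\notin O_c$. Hence $K$ is not an odd cycle, so it has a proper $2$-edge-colouring, which is a covering projection to $F(2,0)$.
\end{proof}

\medskip
\noindent
{\bf Theorem~\ref{t-main} (restated).}
\emph{Let $H$ be a connected graph.
\begin{enumerate}
\item[(i)] {\sc $H$-Cover} is polynomial-time solvable or \NP-complete.
\item[(ii)] {\sc $H$-Cover} is polynomial-time solvable for graphs without semi-edges, or, for every $g\geq 3$, it is \NP-complete for simple graphs of girth at least~$g$.
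\end{enumerate}
In both statements the two cases are separated by a decidable condition on $H$.}

\begin{proof}
The problem belongs to \NP. By Lemma~\ref{l-reduce}, either $H$ is trivial and the problem is polynomial-time solvable, or we may pass to \textsc{Typed $H'$-Cover} for a reduced graph $H'$. If $H'$ is not tame, then Lemma~\ref{l-wild} gives \NP-completeness in both statements.

Suppose $H'$ is tame. By Lemmas~\ref{l-simulate} and~\ref{l-tame}, the unrestricted problem is polynomially equivalent to $\CSP(\Gamma_{H'}^+)$. By the same lemmas, its restrictions to graphs without semi-edges and to simple graphs of girth at least $g$ are both polynomially equivalent to $\CSP(\Gamma_{H'})$. We apply Theorem~\ref{t-csp}. The graph $H'$ and its relations can be computed from $H$, and there are only finitely many $4$-ary operations to test.
\end{proof}

\section{The Strong Dichotomy Conjecture}\label{s-strong}

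In this section we prove Theorem~\ref{t-strong}. By Table~\ref{t-table}, a counterexample must be tame, and the relations $Z_c$ must turn an easy CSP into a hard one. We achieve this by adding a non-affine relation to a system of affine ones.

Let $\lambda_1,\lambda_2,\lambda_3$ be the three non-zero linear forms on $\FF^2$; their sum is zero. Let $Q$ be the following typed graph with vertex set $\FF^2$ and one vertex type. For $i\in\{1,2,3\}$, two vertices $x$ and $y$ are joined by an edge of type $i$ if $\lambda_i(x)\neq\lambda_i(y)$. So the edges of type $i$ form a $4$-cycle. The zero vector has a loop of type $0$, and each other vertex has two semi-edges of type~$0$. Every type $c$ satisfies $c=\bar c$ and $n_c=2$. Hence $Q$ is reduced and tame.

\begin{lemma}\label{l-Q}
$\CSP(\Gamma_Q)$ is polynomial-time solvable and $\CSP(\Gamma_Q^+)$ is \NP-complete.
\end{lemma}

\begin{proof}
For $i\in\{1,2,3\}$, let $\kappa_i$ be the non-zero vector in the kernel of $\lambda_i$. Then
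\[
R_i=\{(x,y,y') : \lambda_i(y)=\lambda_i(x)+1,\ y+y'=\kappa_i\}\qquad\text{and}\qquad O_i=\emptyset .
\]
Moreover, $R_0=\{(x,x,x):x\in\FF^2\}$ and $O_0=\{0\}$. Each of these relations is the solution set of a system of linear equations over $\FF$. So Gaussian elimination solves $\CSP(\Gamma_Q)$.

The set $\Gamma_Q^+$ also contains $Z_0=\FF^2\setminus\{0\}$. We first show how to express $\lambda_i(p)=\lambda_j(q)$ for variables $p$ and $q$. If $i=j$, then we use $R_i(p,y,y')$ and $R_i(q,y,y')$ with new variables $y$ and $y'$. If $i\neq j$, let $k$ be the third index. Take new variables $o$ and $v$, and require $O_0(o)$, $\lambda_k(v)=\lambda_k(o)$, $\lambda_i(v)=\lambda_i(p)$ and $\lambda_j(v)=\lambda_j(q)$. As $\lambda_i+\lambda_j=\lambda_k$, suitable values exist if and only if $\lambda_i(p)=\lambda_j(q)$.

We now reduce from \textsc{Positive $1$-in-$3$-Sat}. A variable $p$ is considered true if $\lambda_1(p)=0$. For each clause $(p_1,p_2,p_3)$, take a new variable $w$, and require $Z_0(w)$ and $\lambda_i(w)=\lambda_1(p_i)$ for $i\in\{1,2,3\}$. For $w\neq 0$ the triple $(\lambda_1(w),\lambda_2(w),\lambda_3(w))$ takes exactly the values $(0,1,1)$, $(1,0,1)$ and $(1,1,0)$. So these constraints can be satisfied if and only if exactly one $p_i$ is true.
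\end{proof}

\medskip
\noindent
{\bf Theorem~\ref{t-strong} (restated).}
\emph{The Strong Dichotomy Conjecture holds for every connected target without semi-edges. However, there is a connected uncoloured graph $H$ on $28$ vertices such that {\sc $H$-Cover} is \NP-complete, but polynomial-time solvable for graphs without semi-edges. So the conjecture is false unless $\PP=\NP$.}

\begin{proof}
A graph with a semi-edge does not cover a graph without semi-edges. So the first statement follows from Theorem~\ref{t-main}(ii).

Let $H$ be obtained from $Q$ by subdividing every edge of type $i\in\{1,2,3\}$ exactly $i$ times and forgetting the types. It has $4+4(1+2+3)=28$ vertices. In its degree partition, the four vertices of $Q$ form one class. Their darts fall into four types, according to the lengths $1,2,3,4$ of their threads. So Lemma~\ref{l-reduce} turns $H$ into $Q$. By Lemmas~\ref{l-simulate} and~\ref{l-Q}, \textsc{$H$-Cover} is \NP-complete. By Lemmas~\ref{l-tame} and~\ref{l-Q}, it is polynomial-time solvable for graphs without semi-edges.
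\end{proof}

\section{Injective Colouring and Star Colouring}\label{s-col}

In this section we prove Theorem~\ref{t-col}. All graphs are now simple. For star colourings we use a known description by orientations (see~\cite{ACKKR04}). An orientation of a properly coloured graph is \emph{good} if, for every arc $uv$, no neighbour of $u$ other than $v$ has the colour of $v$. A proper colouring is a star colouring if and only if it has a good orientation. Indeed, in a star colouring we can orient every two-coloured star towards its centre, whereas the middle edge of a two-coloured path on four vertices cannot be oriented.

The next gadget is a cover of one of the extremal regular graphs studied by Shalu and Antony~\cite{SA22}, and its proof uses the same edge count as their lower bound. To \emph{attach} a graph $W$ with root $w$ to a vertex $v$ is to add a disjoint copy of $W$ and the edge $vw$.

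\begin{lemma}\label{l-pendant}
For all $k\geq 4$ and $g\geq 3$ there is a graph $W$ of girth at least $g$, with a root $w$, that has the following properties when it is attached to a vertex $v$.
\begin{enumerate}
\item[(i)] In every good orientation of a $k$-colouring, the edge $vw$ is directed towards $w$.
\item[(ii)] Any two distinct colours for $v$ and $w$ extend to a $k$-colouring of $W+vw$ with a good orientation in which $vw$ is directed towards $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0$ have as vertices the pairs $(i,j)$ of distinct colours, with an arc from $(i,j)$ to $(\ell,i)$ for every $\ell\notin\{i,j\}$. Give $(i,j)$ colour $i$. Its $k-2$ out-neighbours have the distinct colours outside $\{i,j\}$, and its $k-2$ in-neighbours all have colour $j$. So the orientation is good. Let $W$ be a cover of the underlying graph of $W_0$ of girth at least $g$, as given by Lemma~\ref{l-lift}, and let $w$ be any vertex of $W$. The colouring and the orientation lift to $W$. After permuting the colours, $w$ has its prescribed colour and its in-neighbours have the prescribed colour of $v$. This proves~(ii).

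For (i), note that every vertex of $W$ has degree at least $2(k-2)\geq k$. So two of its neighbours have the same colour, and in a good orientation it has out-degree at most $k-2$. As $W$ has exactly $(k-2)|V(W)|$ edges, no arc leaves $W$.
\end{proof}

\medskip
\noindent
{\bf Theorem~\ref{t-col} (restated).}
\emph{Let $k\geq 4$ and $g\geq 3$.
\begin{enumerate}
\item[(i)] {\sc Injective $k$-Colouring} is \NP-complete for $(k-1)$-regular bipartite graphs of girth at least~$g$.
\item[(ii)] {\sc Star $k$-Colouring} is \NP-complete for graphs of girth at least~$g$.
\end{enumerate}}

\begin{proof}
We first prove (i). Let $H$ be $K_{k,k}$ minus a perfect matching, with the two sides as vertex types and one dart type for each side. Then $H$ is reduced and not tame. An $H$-typed graph is a $(k-1)$-regular graph with a given bipartition. Identify each side of $H$ with $\{1,\dots,k\}$, such that $i$ and $j$ on different sides are adjacent if and only if $i\neq j$. Then the type-preserving covering projections of a simple $H$-typed graph are exactly its injective $k$-colourings. So (i) follows from Lemma~\ref{l-wild}.

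For (ii) we reduce from \textsc{$k$-Colouring}. Let $X$ be a graph without isolated vertices. For each vertex $x$ of $X$, say of degree $d$, take a path $h_1a_1h_2a_2\cdots a_{gd-1}h_{gd}$. We call the vertices $h_i$ \emph{hubs}. Give each of $h_g,h_{2g},\dots,h_{dg}$ one new neighbour, called a \emph{port}, and assign these ports to the $d$ edges at $x$. For every edge of $X$, make its two ports adjacent. Finally, attach $k-2$ copies of $W$ to every hub. Let $G$ be the resulting graph. A cycle of $G$ that is not in a copy of $W$ runs along one of the paths between two distinct ports. So $G$ has girth at least~$g$.

Suppose $G$ has a star $k$-colouring. By Lemma~\ref{l-pendant}(i), the $k-2$ roots adjacent to a hub have distinct colours, which appear on no other neighbour of that hub. So its other neighbours all have the one remaining colour. Hence, for each $x$, all vertices $a_i$ and all ports of $x$ have the same colour. As the two ports of an edge are adjacent, this gives a $k$-colouring of $X$.

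Conversely, let $c$ be a $k$-colouring of $X$. Give colour $c(x)$ to all vertices $a_i$ and all ports of $x$. Colour the hubs of $x$ in order. For each hub avoid $c(x)$, the colour of the previous hub, and also $c(y)$ if the hub carries the port of the edge $xy$. This is possible as $k\geq 4$. Give the roots adjacent to a hub the $k-2$ colours other than $c(x)$ and the colour of the hub, and extend by Lemma~\ref{l-pendant}(ii). Direct the edges from the vertices $a_i$ and the ports towards the hubs, and direct the edges between ports arbitrarily. Each $a_i$ and each port has two neighbours, with distinct colours. The out-neighbours of a hub are its roots. So the orientation is good, and we have a star $k$-colouring of~$G$.
\end{proof}

\section{Conclusions}\label{s-con}

We have classified the complexity of \textsc{$H$-Cover} for all connected targets, for arbitrary inputs and for simple inputs. For simple inputs, a fixed lower bound on the girth makes no difference. Among simple inputs, inputs with loops and multiple edges, and arbitrary inputs, only the presence of semi-edges can change the complexity. We close with three questions.

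For tame targets our criterion is algebraic, and the algorithm is the general one of Bulatov and Zhuk. However, the relations in $\Gamma_H$ are very special. Apart from the unary ones, each of them says that a value $x$ determines either one value or an unordered pair of values.

\begin{open}
Describe in graph-theoretic terms the tame graphs $H$ for which $\Gamma_H$ satisfies the condition of Theorem~\ref{t-csp}.
\end{open}

\noindent
An injective $k$-colouring of an arbitrary graph is a homomorphism to $K_k$ that is injective on every neighbourhood. The classification of these \emph{locally injective} homomorphism problems is a further known question (see~\cite{FK08}). Our parity checks rely on every dart at the centre of a star being used, so they do not apply to it directly.

\begin{open}
Is the problem of deciding if a graph has a locally injective homomorphism to $H$ polynomial-time solvable or \NP-complete for every fixed graph $H$?
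\end{open}

\noindent
Finally, mirrors are very large, and our construction gives no control over their genus.

\begin{open}
Determine the complexity of {\sc $H$-Cover} for planar input graphs, for every target $H$.
\end{open}

\end{document}
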